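\documentclass{article}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newcommand{\R}{\mathbb R}
\newcommand{\CC}{\mathbb C}
\newcommand{\A}{\mathcal A}
\newcommand{\M}{\mathcal M}
\newcommand{\eps}{\varepsilon}

\title{Blow-up Profiles and Blow-up Sets of Semilinear Parabolic Systems}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We classify the profiles of solutions of semilinear parabolic systems at points where they blow up like a stable solution of the underlying ODE. The system may have any order and any diffusion matrix compatible with its scaling. No maximum principle, energy or symmetry is assumed. Either a whole neighbourhood of the point blows up, or the profile is governed by a homogeneous polynomial of finite even degree. If all blow-up points are of this kind, the blow-up set is therefore the whole domain or has codimension at least one, and in the latter case it is discrete in one space dimension. The results apply to the Friedman--Giga system with unequal diffusivities, the complex Ginzburg--Landau equation and higher order heat equations.
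\end{abstract}

\section{Introduction}

Let $\Omega\subset\R^n$ be a domain and let $u:\Omega\times(0,T)\to\R^N$ be a classical solution of
\begin{equation}\label{pde}
\partial_tu=\A u+F(u),
\end{equation}
where $\A$ is an elliptic operator of order $q=2m$ and $F$ is a superlinear homogeneous nonlinearity. The \emph{blow-up set} $S$ consists of the points of $\Omega$ near which $u$ is unbounded as $t\to T$. The main examples, with all exponents larger than $1$ and $\mu_i>0$, are
\begin{gather}
\partial_tu_1=\mu_1\Delta u_1+|u_2|^{p_1},\qquad \partial_tu_2=\mu_2\Delta u_2+|u_1|^{p_2},\label{FG}\\
\partial_tu=(1+i\gamma_1)\Delta u+(1+i\gamma_2)|u|^{p-1}u,\label{CGL}\\
\partial_tu=-(-\Delta)^mu+|u|^{p-1}u.\label{HO}
\end{gather}
We ask which shapes $u$ can take near a blow-up point, and how large $S$ can be.

For the scalar equation $u_t=\Delta u+u^p$ with subcritical $p$, the answers are classical. Giga and Kohn \cite{GK} showed that $u$ behaves to leading order like a solution of the ODE. Filippas--Kohn \cite{FK}, Herrero--Vel\'azquez \cite{HV} and Vel\'azquez \cite{V1} found the possible profiles. Chen and Matano \cite{CM} proved that $S$ is finite on an interval, and Vel\'azquez \cite{V2} bounded its $(n-1)$-dimensional measure. The proofs use the maximum principle, the zero number or a self-adjoint linearization.

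Much less is known without these tools. For \eqref{FG} with $\mu_1=\mu_2$, Andreucci, Herrero and Vel\'azquez \cite{AHV} classified the leading term in similarity variables; see also Zaag \cite{Za}. Single point blow-up was proved for radially decreasing solutions by Friedman--Giga \cite{FG}, Souplet \cite{So} and Mahmoudi--Souplet--Tayachi \cite{MST}. Solutions with particular profiles have been constructed for \eqref{FG} with $\mu_1\ne\mu_2$ in \cite{GNZ1}, and for \eqref{CGL} in \cite{MZ,NZ,DNZ}. For \eqref{HO} with $m$ odd they were constructed in \cite{GNZ2}, following formal work of Galaktionov \cite{Ga}. As noted in \cite{GNZ1}, classification is the first step towards showing that these profiles are generic. We know of no classification for $\mu_1\neq\mu_2$, for $\gamma_1\neq0$ or for $m\ge2$. Nor do we know of an analogue of the theorems of Chen--Matano and Vel\'azquez on $S$ in these cases.

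In this work we classify the profiles at ODE-type blow-up points for a class of systems containing all three examples, and we bound the size of $S$. The main difficulty is to show that a blow-up point which is degenerate to infinite order is an interior point of $S$. For a system this cannot be read from the leading term in similarity variables, because that term may be a stable mode of the ODE which says nothing about $S$.

\section{Main Result and Outline of The Proof}

\subsection{Statement of The Main Theorem}

We make three assumptions on the system.
\begin{enumerate}
\item[(H1)] $\A=\sum_{|\alpha|=q}A_\alpha\partial^\alpha$ has constant real matrix coefficients. For $\omega\in\R^n\setminus\{0\}$, the eigenvalues of $\sum A_\alpha(i\omega)^\alpha$ have negative real part.
\item[(H2)] There is a real matrix $\Lambda$ which commutes with all $A_\alpha$, is diagonalizable over $\CC$, and has eigenvalues of positive real part, such that $F(\lambda^\Lambda u)=\lambda^{\Lambda+1}F(u)$ for $\lambda>0$. Also $F\in C^1$ and $F'(0)=0$.
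\item[(H3)] Put $G(w)=F(w)-\Lambda w$. We are given a compact real analytic manifold $\M\subset\R^N\setminus\{0\}$ of zeros of $G$, near which $F$ is analytic. For $\kappa\in\M$, the matrix $G'(\kappa)$ has $1$ as a simple eigenvalue and $0$ as an eigenvalue of algebraic multiplicity $\dim\M$. Its other eigenvalues have negative real part.
\end{enumerate}
For $\kappa\in\M$, the function $(T-t)^{-\Lambda}\kappa$ solves the ODE. The eigenvalue $1$ comes from time translation and has eigenvector $\Lambda\kappa$. Let $\ell_\kappa$ be the left eigenvector with $\ell_\kappa\Lambda\kappa=1$, and define the scalar operator
$$\mathcal D_\kappa f=\ell_\kappa\,\A\big(f\,\Lambda(\Lambda+1)\kappa\big).$$

With $\tau=-\log(T-t)$, the function $W(x,\tau)=(T-t)^\Lambda u(x,t)$ solves
\begin{equation}\label{Weq}
W_\tau=e^{-\tau}\A W+G(W).
\end{equation}
We call $x_0$ an \emph{ODE point} if $|W|\le K$ in a fixed neighbourhood of $x_0$ for large $\tau$, and for every $R$
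$$\min_{\kappa\in\M}\ \sup_{|y|\le R}|W(x_0+e^{-\tau/q}y,\tau)-\kappa|\to0\quad\text{as }\tau\to\infty .$$

Let $Q_\tau$ be nonzero real homogeneous polynomials of degree $d$, let $\kappa_\tau\in\M$, and put $r(\tau)=(e^{-\tau}/|Q_\tau|)^{1/d}$. Here $|\cdot|$ is any norm on polynomials of degree $d$. We say that $u$ has \emph{profile} $(Q_\tau,\kappa_\tau)$ at $0$ if all limit points of $Q_\tau/|Q_\tau|$ are nonnegative and, for every $A>0$,
\begin{equation}\label{profile}
\sup\big|(s+Q_\tau(x))^\Lambda u(x,T-s)-\kappa_\tau\big|\to0\quad\text{as }\tau\to\infty .
\end{equation}
The supremum is over $|x|\le Ar(\tau)$ and $0<s\le e^{-\tau}$ with $s+Q_\tau(x)\ge e^{-\tau}/A$. Taking $s=e^{-\tau}$ gives the usual intermediate profile, and letting $s\to0$ gives the final profile.

\begin{thm}\label{main}
Assume (H1)--(H3) and let $0$ be an ODE point. Then $u$ satisfies one of three alternatives.
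\begin{enumerate}
\item On a neighbourhood of $0$, $W(\cdot,\tau)$ converges smoothly to a real analytic map into $\M$. In particular $0$ is an interior point of $S$.
\item $u$ has a profile $(Q_\tau,\kappa_\tau)$ of degree $q$, with $Q_\tau\to0$ and
\begin{equation}\label{law}
\partial_\tau Q_\tau=Q_\tau\,\mathcal D_{\kappa_\tau}Q_\tau-\tfrac12\mathcal D_{\kappa_\tau}(Q_\tau^2)+o(|Q_\tau|^2).
\end{equation}
\item $u$ has a profile $(Q,\kappa)$ independent of $\tau$, where $Q\ge0$ has even degree $d>q$.
\end{enumerate}
\end{thm}

\begin{thm}\label{set}
Assume (H1)--(H3). If $n=1$, every ODE point is an isolated point or an interior point of $S$. For any $n$, if all points of $S$ are ODE points, then either $S=\Omega$ or $\dim_H S\le n-1$.
\end{thm}

For time-monotone solutions of \eqref{FG}, no assumption on the singularity is needed.

\begin{thm}\label{mono}
Let $\Omega$ be smooth and bounded, $p_1,p_2>1$ and $\mu_1,\mu_2>0$. Let $u\ge0$ be a classical solution of \eqref{FG} with zero boundary values and $\partial_tu\ge0$, which blows up at time $T$. Then every point of $S$ is an ODE point and falls under case 2 or 3 of Theorem \ref{main}. Hence $\dim_HS\le n-1$, and $S$ is discrete in $\Omega$ if $n=1$.
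\end{thm}

\subsection{Remarks About Assumptions}

The three examples satisfy (H1)--(H3), and in each of them $\mathcal D_\kappa=b\Delta^m$ for a constant $b$.
\begin{itemize}
\item For \eqref{FG}, $\Lambda=\operatorname{diag}(\beta_1,\beta_2)$ with $\beta_i=\frac{p_i+1}{p_1p_2-1}$, and $\M$ is the positive zero of $G$. The eigenvalues are $1$ and $-1-\beta_1-\beta_2$, and $b=\frac{(\mu_1+\mu_2)(\beta_1+1)(\beta_2+1)}{\beta_1+\beta_2+2}$.
\item For \eqref{CGL}, $\Lambda=\frac{1+i\gamma_2}{p-1}$ and $\M$ is a circle. The eigenvalues are $1$ and $0$, and $b=\frac{p-\gamma_2^2-(p+1)\gamma_1\gamma_2}{p-1}$.
\item For \eqref{HO}, $\Lambda=\frac1{p-1}$, $\M$ has two points, and $b=(-1)^{m+1}\frac p{p-1}$.
\end{itemize}
Proposition \ref{rates} shows that case 2 is impossible when $b<0$. When $b>0$ and $n=1$, it forces exactly the constants of the examples in \cite{GNZ1,MZ,GNZ2}. We do not determine the rate when $b=0$. We also do not prove that $Q_\tau/|Q_\tau|$ converges in case 2 when $n\ge2$.

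The restriction to ODE points is natural. Numerical and asymptotic studies find other self-similar singularities for both \eqref{CGL} and \eqref{HO}; see \cite{PS,BGW}.

\subsection{Outline of The Proof}

Near $\M$ we use a coordinate $\xi$ such that $T+e^{-\tau}\xi(W(x,\tau))$ is the blow-up time predicted by the ODE from the value $u(x,t)$. In Section \ref{apriori} we extend $W$ holomorphically in $x$ and follow the radius $r_k$ of a complex domain on which $|\xi|\le\eps$ at time $\tau_k=kh$.

In Section \ref{asympt} we show that $r_k$ either has a positive limit or is exponentially small along a subsequence. A positive limit gives case 1. Otherwise a frequency argument produces the homogeneous polynomial. Sections \ref{neutral} and \ref{expo} treat the degrees $d=q$ and $d>q$, and Section \ref{appl} proves Theorem \ref{mono}.

Several tools are adapted from earlier work. The holomorphic extension uses the parameter trick of Angenent \cite{An}, localized as in \cite{EPS}. Similar complex domains occur in the control theory of the heat equation \cite{MRR}. Following a solution on a region whose radius is tied to its leading mode also appears in \cite{BL}. The frequency argument is a version of the three annulus argument of \cite{Si}.

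\section{Apriori Estimates}\label{apriori}

We write $B_r\subset\R^n$ and $\mathbb B_r\subset\CC^n$ for balls about $0$. For any $(x_0,\tau_0)$, the function $v(y,\sigma)=W(x_0+e^{-\tau_0/q}y,\tau_0+\sigma)$ solves
\begin{equation}\label{veq}
v_\sigma=e^{-\sigma}\A v+G(v).
\end{equation}
We use the following linear theory from \cite{Ei,Sol}. The fundamental solution of $\partial_t-\A$ satisfies
\begin{equation}\label{kernel}
|\partial^\alpha\Gamma(y,t)|\le Ct^{-(n+|\alpha|)/q}\exp\big(-c(|y|t^{-1/q})^{q/(q-1)}\big).
\end{equation}
For systems which satisfy the eigenvalue condition of (H1) uniformly and have bounded H\"older coefficients, the local $L^p$ and Schauder estimates hold. The Cauchy problem for such systems is uniquely solvable in parabolic H\"older spaces, with uniform bounds.

\subsection{Coordinates For The ODE}

\begin{lem}\label{ode}
On a complex neighbourhood of $\M$ there are holomorphic maps $\xi,\Pi,\eta$, real at real points, such that
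$$w=(1+\xi)^{-\Lambda}(\Pi+\eta),\qquad 1+\xi(\lambda^{-\Lambda}w)=\lambda(1+\xi(w))\quad(\lambda\text{ near }1).$$
The maps $\xi$ and $\eta$ vanish on $\M$, and $\Pi$ sends real points to $\M$. There is $\gamma>0$ such that along orbits of $w'=G(w)$ in this neighbourhood,
$$\xi'=\xi,\qquad \Pi'=0,\qquad |\eta(\sigma)|\le Ce^{-\gamma\sigma}|\eta(0)|.$$
Each $\kappa\in\M$ is the centre of a holomorphic chart $X=(\xi,\vartheta,\nu)$, onto a product of balls of fixed radius, in which the ODE reads $X'=V(X)=(\xi,0,g(X))$ with
\begin{equation}\label{diss}
g(\xi,\vartheta,0)=0,\qquad \operatorname{Re}\langle\partial_\nu g\,a,a\rangle\le-\gamma|a|^2\quad\text{for all vectors }a .
\end{equation}
\end{lem}

\begin{proof}
$G$ vanishes on the complexification of $\M$. The Lyapunov--Perron contraction gives the strong stable manifold of each of these zeros, and it depends holomorphically on the base point and on the stable component. By (H3) these manifolds foliate a complex hypersurface $\Sigma$ near $\M$, transverse to $\Lambda\kappa$.

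Define $\xi$ by the condition $\hat w:=(1+\xi)^\Lambda w\in\Sigma$. Let $\Pi$ be the base point of the leaf through $\hat w$, and let $\eta=\hat w-\Pi$. By (H2), $w'=G(w)$ is equivalent to
$$\xi'=\xi,\qquad \hat w'=G(\hat w)/(1+\xi).$$
Take coordinates $\vartheta$ on the base and $\nu$ along the leaves, with a Hermitian product adapted to the stable part of $G'(\kappa)$. This gives \eqref{diss}. Since $|\eta|$ and $|\nu|$ are comparable, it also gives the decay of $\eta$. The constants are uniform because $\M$ is compact.
\end{proof}

\subsection{Estimates in The Real Domain}

\begin{lem}\label{local}
Let $v$ solve \eqref{veq} on $B_L\times[0,h]$, with $L\ge2$, and let $\bar v'=G(\bar v)$. Suppose $|v|,|\bar v|\le K$ and $|v(\cdot,0)-\bar v(0)|\le a$. Then
$$|v(y,\sigma)-\bar v(\sigma)|\le C(h,K)\,(a+e^{|y|-L}).$$
\end{lem}

\begin{proof}
Let $\chi$ be a cut-off supported in $B_L$ and equal to $1$ on $B_{L-1}$. Then $z=\chi(v-\bar v)$ solves
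$$z_\sigma=e^{-\sigma}\A z+Pz+\sum_{|\alpha|<q}\partial^\alpha b_\alpha ,$$
where $P$ and $b_\alpha$ are bounded and $b_\alpha=0$ on $B_{L-1}$. The weight $\psi=a+e^{|y|-L}$ satisfies $\psi(y')\le e^{|y-y'|}\psi(y)$ and $|b_\alpha|\le C\psi$. By \eqref{kernel}, $\int|\partial^\alpha\Gamma(y,t)|e^{|y|}dy\le Ct^{-|\alpha|/q}$ for $t\le1$. Duhamel's formula and Gronwall's inequality now bound $\sup|z|/\psi$.
\end{proof}

The next lemma extends the no blow-up criterion of \cite{GK} to our systems.

\begin{lem}\label{reg}
There are $\delta_0,L_0,C$, depending on $K$, with the following property. If $v$ solves \eqref{veq} on $B_{L_0}\times[0,\infty)$ with $|v|\le K$ and $|v(\cdot,0)|\le\delta_0$, then $|e^{\sigma\Lambda}v|\le C$ on $B_1\times[0,\infty)$.
\end{lem}

\begin{proof}
Fix $h_1$ so that convolution with $e^{-h_1\Lambda}\Gamma(\cdot,1-e^{-h_1})$ has norm at most $\frac14$ on $L^\infty$. Suppose that $|v(\cdot,0)|\le a$ on $B_L$, where $a$ is small and $L=4\log(1/a)$. Lemma \ref{local} gives $|v|\le Ca$ on $B_{L/2}\times[0,h_1]$, so $F(v)=o(a)$ there. Duhamel's formula with a cut-off at radius $L/2$ then gives
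$$|v(0,h_1)|\le a/4+o(a)+Ce^{-L/2}\le a/2 .$$
Apply this at every point, at the times $ih_1$, with $a=2^{-i}\delta_0$. The total loss of radius is $\sum_i4e^{-ih_1/q}\log(2^i/\delta_0)<\infty$. Thus $|v|\le Ce^{-c\sigma}$ on $B_2$ if $L_0$ is large.

The function $U(y,s)=s^{-\Lambda}v(y,-\log s)$ solves $-U_s=\A U+F(U)$. Let $U_i$ be its components in the eigenspaces of $\Lambda$, and let $\beta_i$ be the real parts of the eigenvalues. Put $[U]=\max_i|U_i|^{1/\beta_i}$. Then $[\lambda^\Lambda U]=\lambda[U]$ and $|F_i(U)|\le C[U]^{\beta_i+1}$. We have shown that $[U]\le Cs^{-\theta}$ on $B_2$ for some $\theta\in[0,1)$.

Since $\A$ preserves the eigenspaces, on any smaller ball we get
$$|U_i|\le C+C\int_s^1 {s'}^{-\theta(\beta_i+1)}\,ds'.$$
Here the cut-off terms are bounded because $\Gamma$ vanishes to infinite order at $t=0$ away from $y=0$. So on the smaller ball $\theta$ can be replaced by $\max\{0,\theta-(1-\theta)/(2\max_i\beta_i)\}$. Finitely many such steps reach $\theta=0$.
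\end{proof}

\subsection{Estimates in The Complex Domain}

Fix a small $c_0\in(0,\frac12)$, depending on $\A$. For $z\in\CC^n$ put
$$|z|_*=\min_{x\in\R^n}\big(|x|+|z-x|/c_0\big),\qquad D(r)=\{|z|_*<r\},\qquad \|f\|_r=\sup_{D(r)}|f| .$$
This is a real norm with $|z|\le|z|_*\le|z|/c_0$, and $D(r)\cap\R^n=B_r$. The domain $D(r)$ is the union of the complex balls with centre $x\in B_r$ and radius $c_0(r-|x|)$.

\begin{lem}\label{hol}
Let $v$ solve \eqref{veq} on $B_R\times[0,h]$ with $|v|\le K$, and let $\kappa\in\M$.
\begin{enumerate}
\item[(a)] There are $a_0$ and $C$, independent of $R$, with the following property. Suppose $v(\cdot,0)$ extends holomorphically to $D(R)$ with $|v-\kappa|\le a\le a_0$. Then $v$ extends to a solution on $D(R-\log\frac1a-5)\times[0,h]$, holomorphic in $y$, with $|v-\kappa|\le Ca$.
\item[(b)] There are $a_R$ and $C_R$ such that, if $|v-\kappa|\le a\le a_R$ on $B_R\times[0,h]$, then $v(\cdot,h)$ extends holomorphically to $D(R-5)$ with $|v-\kappa|\le C_Ra$.
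\end{enumerate}
\end{lem}

\begin{proof}
(a) Put $R'=R-\log\frac1a$. By Lemma \ref{local}, $|v-\kappa|\le Ca$ on $B_{R'}\times[0,h]$. Cauchy's estimates control the derivatives of the initial data. Hence the parabolic $C^{q+1/2}$ norm of $v-\kappa$ on $B_{R'-1}\times[0,h]$ is at most $Ca$. Take a cut-off $\chi$ supported in $B_{R'-1}$ and equal to $1$ on $B_{R'-2}$. Then $z=\chi(v-\kappa)$ solves
$$z_\sigma=e^{-\sigma}\A z+G(\kappa+z)+H\quad\text{on }\R^n ,$$
where $H$ has H\"older norm at most $Ca$ and vanishes on $B_{R'-2}$.

Let $\phi$ be the mollification of $(R'-4-|y|)_+$ at scale $1$. Then $|\nabla\phi|\le1$, the higher derivatives of $\phi$ are bounded independently of $R$, and
$$(R'-5-|y|)_+\le\phi\le(R'-3-|y|)_+ .$$
For $\zeta\in\R^n$ with $|\zeta|<c_0$, the map $y\mapsto y+\zeta\phi(y)$ is a diffeomorphism which is the identity outside $B_{R'-3}$. So $z^\zeta(y,\sigma)=z(y+\zeta\phi(y),\sigma)$ solves
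\begin{equation}\label{def}
z^\zeta_\sigma=e^{-\sigma}\A_\zeta z^\zeta+G(\kappa+z^\zeta)+H ,
\end{equation}
where $\A_\zeta$ is obtained from $\A$ by replacing $\partial_j$ with $\partial_j-\frac{\partial_j\phi}{1+\zeta\cdot\nabla\phi}\,\zeta\cdot\nabla$.

Now let $\zeta\in\mathbb B_{c_0}$ be complex. For small $c_0$ the operators $\partial_\sigma-e^{-\sigma}\A_\zeta$ are uniformly parabolic, and they depend holomorphically on $\zeta$. The initial data are also holomorphic in $\zeta$, with $C^{q+1}$ norm at most $Ca$, because $|y+\zeta\phi(y)|_*\le R'-2$ for $y\in B_{R'-2}$. The term $G(\kappa+z)-G'(\kappa)z$ is holomorphic and quadratically small. The Schauder estimate and the contraction principle therefore give a solution of \eqref{def} of norm at most $Ca$, holomorphic in $\zeta$. By uniqueness it equals $z^\zeta$ for real $\zeta$.

For fixed $y$, the map $\zeta\mapsto\kappa+z^\zeta(y,\sigma)$ extends $v(\cdot,\sigma)$ to the complex ball with centre $y$ and radius $c_0\phi(y)$. If two such balls meet, their intersection is convex and contains real points, so the extensions agree. These balls cover $D(R'-5)$. The equation extends by the identity theorem.

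(b) Repeat the argument on $[h/2,h]$ with $R'=R$, using $(2\sigma/h-1)\phi$ in place of $\phi$. The data at time $h/2$ no longer depend on $\zeta$. Equation \eqref{def} gains a first order term whose coefficients are holomorphic in $\zeta$ and bounded in terms of $R$.
\end{proof}

From now until Section \ref{appl}, $0$ is an ODE point. Fix $h$ so that the ODE flow halves $|\eta|$ in time $h$. Put $\tau_k=kh$ and $\kappa_\tau=\Pi(W(0,\tau))$. Let $\xi_k,\Pi_k,\eta_k$ be the compositions of $\xi,\Pi,\eta$ with $W(\cdot,\tau_k)$. Given radii $r_k$, we write
$$R_k=r_ke^{\tau_k/q},\qquad r_k'=r_k(1-R_k^{-1/2}).$$

\begin{prop}\label{radii}
For every small $\eps>0$ there are $L$, $k_0$ and radii $r_k$, $k\ge k_0$, with the following properties.
\begin{enumerate}
\item[(i)] $R_k\to\infty$ and $r_{k+1}\le r_k'$.
\item[(ii)] $W(\cdot,\tau_k)$ is holomorphic on $D(r_k)$, and there $|\xi_k|,|\eta_k|,|\Pi_k-\kappa_{\tau_k}|\le\eps$. If $r_k<r_{k-1}'$, we call $k$ \emph{saturated}, and then $\|\xi_k\|_{r_k}=\eps$.
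\item[(iii)] For $\tau\in[\tau_k,\tau_{k+1}]$, $W(\cdot,\tau)$ is holomorphic on $D(r_k-Le^{-\tau_k/q})$ with $|W-\kappa_{\tau_k}|\le C_0\eps$, where $C_0$ does not depend on $\eps$. Moreover $e^{-\tau}\|\A W\|_{r_k'}\le C/R_k$.
\item[(iv)] $\|\eta_k\|_{r_k}\to0$. If $r_k\to0$, then also $\|\Pi_k-\kappa_{\tau_k}\|_{r_k}\to0$.
\end{enumerate}
\end{prop}

\begin{proof}
By Lemmas \ref{local} and \ref{hol}(b), for each fixed $R$ the function $W(\cdot,\tau)$ is eventually holomorphic on $D(Re^{-\tau/q})$, and
\begin{equation}\label{start}
\|W(\cdot,\tau)-\kappa_\tau\|_{Re^{-\tau/q}}\to0 .
\end{equation}
Choose $R_*$ large. Then choose $k_0$ so that for all $k\ge k_0$ the bounds in (ii) hold on $D(R_*e^{-\tau_k/q})$ with $\eps/2$ in place of $\eps$. Set $R_{k_0}=R_*$.

Suppose (ii) holds up to $k$ and $R_k\ge R_*$. Lemma \ref{hol}(a) gives the first part of (iii). Cauchy's estimate gives $e^{-\tau}\|\A W\|_{r'_k}\le CR_k^{-q/2}\le C/R_k$. Comparing \eqref{Weq} with the ODE, we obtain on $D(r_k')$
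\begin{equation}\label{step}
|\xi_{k+1}-e^h\xi_k|+|\Pi_{k+1}-\Pi_k|\le C/R_k,\qquad|\eta_{k+1}|\le\tfrac12|\eta_k|+C/R_k .
\end{equation}
Let $r_{k+1}$ be the largest $r\le r_k'$ with $\|\xi_{k+1}\|_r\le\eps$. Since $r_k'e^{\tau_{k+1}/q}\ge e^{h/(2q)}R_k$, we have $R_{k+1}\ge R_*$. The bound on $\eta_{k+1}$ follows from \eqref{step}.

To bound $\Pi$, apply the Schwarz lemma to each increment. For $j<l\le k+1$,
\begin{equation}\label{osc}
\|\Pi_l-\Pi_l(0)\|_{r_l}\le\|\Pi_j-\Pi_j(0)\|_{r_l}+C\sum_{i=j}^{l-1}\frac{r_l}{r_iR_i}.
\end{equation}
Group the indices $i$ according to the integer $a\ge0$ for which $2^a\le r_i/r_l<2^{a+1}$. In a group with first index $i_0$ we have $R_i\ge\frac12R_{i_0}e^{(i-i_0)h/q}$. The sum is therefore at most $C/\min_{j\le i<l}R_i$. With $j=k_0$ and $R_*$ large, this closes the induction.

For any $R$, \eqref{start} gives $R_{k+1}\ge\min\{e^{h/(2q)}R_k,R\}$ for large $k$. Hence $R_k\to\infty$. Statement (iv) now follows from \eqref{step} and \eqref{osc}.
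\end{proof}

We fix $\eps$ so that $C_0\eps$ is much smaller than the radius of the charts in Lemma \ref{ode}. Put $\Theta(z,\tau)=e^{-\tau}\xi(W(z,\tau))$. For $\tau\in[\tau_k,\tau_{k+1}]$, on $D(r_k')$ we have
\begin{equation}\label{theta}
\partial_\tau\Theta=e^{-2\tau}\,d\xi(W)\,\A W=O(e^{-\tau}/R_k),\qquad\partial_\tau\Pi(W)=O(1/R_k).
\end{equation}

\section{Asymptotic Analysis of The Profile}\label{asympt}

\subsection{A Dichotomy For The Radii}

We first show that $r_k$ cannot tend to zero slowly. Estimate \eqref{theta} is not accurate enough for this. We need a single holomorphic function which predicts the size of $\xi$ from time $\tau_j$ up to time $M\tau_j$, for arbitrarily large $M$. The proof of the following proposition is postponed to the end of the section.

\begin{prop}\label{shadow}
Suppose $\log(1/r_k)=o(k)$. Let $M\ge2$ be an integer and put $\rho_j=8Me^{-3\tau_j/(4q)}$. There is $C_M$ such that for each large $j$ there is a holomorphic function $f_j$ on $D(r_j-\rho_j)$ with
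\begin{enumerate}
\item[(a)] $\|f_j\|_{r_l-\rho_j}\le C_Me^{-\tau_l}$ for $j\le l\le Mj$;
\item[(b)] $\|f_j\|_{r_l+\rho_j}\ge C_M^{-1}e^{-\tau_l}$ for saturated $l$ with $j<l\le Mj$.
\end{enumerate}
\end{prop}

We combine it with a three circles inequality for the domains $D(r)$, proved in the Appendix.

\begin{lem}\label{three}
There are $c_1,A_1>0$ with the following property. Let $0<a<b<c$, $t_1=\log(c/b)$ and $t_2=\log(c/a)$. Every bounded holomorphic $f$ on $D(c)$ satisfies
$$\|f\|_b\le\|f\|_a^\omega\|f\|_c^{1-\omega},\qquad
\omega=\max\Big\{\frac{t_1+\log c_0}{t_2},\ \frac{c_1}{1+t_2}\Big(\frac{t_1}{t_2}\Big)^{A_1}\Big\}\in(0,1).$$
\end{lem}

\begin{prop}\label{dich}
If $\log(1/r_k)=o(k)$, then $\lim r_k>0$.
\end{prop}

\begin{proof}
Put $\Delta_j=\log(r_j/r_{2j})$, so that $\Delta_j=o(j)$. Since $R_k$ grows exponentially, all unsaturated steps after $j$ together change $\log r_k$ by $O(e^{-c'j})$ for some $c'>0$.

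Suppose $j$ is large and $\Delta_j\ge1/j$. Then $(j,2j]$ contains saturated indices. Let $l$ be the last one. Apply Lemma \ref{three} to $f_j$ with
$$a=r_{Mj}-\rho_j,\qquad b=r_l+\rho_j,\qquad c=r_j-\rho_j .$$
Up to exponentially small errors, $t_1=\Delta_j$ and $t_2=\log(r_j/r_{Mj})$. Proposition \ref{shadow} gives $e^{-2\tau_j}\le C_M^2e^{-\omega M\tau_j-(1-\omega)\tau_j}$, that is,
\begin{equation}\label{om}
\omega\le\frac{1+C'_M/j}{M-1}.
\end{equation}

First take $M=4$ and use the first expression for $\omega$. Since $\Delta_j=o(j)$, we get
$$\Delta_{2j}\ge2\Delta_j-C_*$$
for a constant $C_*\ge2$. This inequality is trivial when $\Delta_j<1/j$, so it holds for all large $j$. If $\Delta_j>C_*$, then $\Delta_{2^ij}-C_*\ge2^i(\Delta_j-C_*)$ for all $i$, which contradicts $\Delta_j=o(j)$. Hence $\Delta_j\le C_*$ for all large $j$.

Next take $M=2^J$, so that $t_2\le JC_*+1$. If $J$ is a sufficiently large constant, \eqref{om} and the second expression for $\omega$ give $t_2\ge4Jt_1$. Up to an exponentially small error, $t_2=\sum_{i<J}\Delta_{2^ij}$. So $\Delta_{2^ij}\ge2\Delta_j$ for some $1\le i<J$. We can repeat the argument at the index $2^ij$, and doing so indefinitely contradicts the bound $C_*$.

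Therefore $\Delta_j<1/j$ for all large $j$. Thus $\sum_i\Delta_{2^i}<\infty$ and $\lim r_k>0$.
\end{proof}

\subsection{The Limiting Polynomial}

Assume now that $r_k\to0$. Define $\Theta_*=\Theta(\cdot,\tau_k)$ on $D(r_k)\setminus D(r_{k+1})$, and $\Theta_*(0)=0$. Integrating \eqref{theta} gives
\begin{equation}\label{approx}
\|\Theta_*-\Theta(\cdot,\tau_k)\|_{r_k}=o(e^{-\tau_k}).
\end{equation}
Put $g_k(\zeta)=e^{\tau_k}\Theta_*(r_k\zeta)$.

\begin{prop}\label{poly}
There is an integer $d\ge q$ such that $r_{k+1}/r_k\to e^{-h/d}$. Every subsequence of $g_k$ has a further subsequence converging locally uniformly on $\CC^n$ to a real homogeneous polynomial $P$ of degree $d$ with $\|P\|_1=\eps$.
\end{prop}

\begin{proof}
By Proposition \ref{dich} there is a non-integer $\bar d>1$ such that $a_k=\bar d\log(1/r_k)-\tau_k$ is unbounded above.

\emph{Step 1: compactness.} Consider a sequence of indices $k\to\infty$ satisfying
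\begin{equation}\label{rec}
a_j\le a_k+C\quad\text{for all }k_0\le j\le k .
\end{equation}
Equivalently, $e^{\tau_k-\tau_j}\le C(r_j/r_k)^{\bar d}$. If $r_k\zeta\in D(r_j)\setminus D(r_{j+1})$ with $j<k$, then $|g_k(\zeta)|\le\eps e^{\tau_k-\tau_j}\le C|\zeta|_*^{\bar d}$. On $D(1)$ we have $|g_k|\le\eps$. For each fixed $i$, \eqref{approx} shows that $g_k$ is within $o(1)$ of a holomorphic function on $D(r_{k-i}/r_k)$, and $r_{k-i}/r_k\ge ce^{ih/\bar d}$. By the theorems of Montel and Liouville, a subsequence converges to a real polynomial $P$ with $\deg P<\bar d$ and $P(0)=0$.

Fix $i$ with $r_{k-i}\ge2r_k$. An unsaturated step changes the radius by a factor $1-o(1)$, so $(k-i,k]$ contains a last saturated index $l$, and $r_l/r_k\to1$. Thus $\|P\|_1\ge\eps$, and hence $\|P\|_1=\eps$.

The function $r\mapsto\|P\|_r$ is continuous and increases strictly from $0$. By \eqref{step}, the definition of the radii and induction on $i$,
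\begin{equation}\label{ratio}
r_{k+i}/r_k\to\theta_i,\qquad\text{where }\|P\|_{\theta_i}=e^{-ih}\eps .
\end{equation}

\emph{Step 2: all indices satisfy \eqref{rec}.} Call $k$ a record if $a_j\le a_k$ for all $j\le k$. There are infinitely many records. Equivalence of norms gives $\|P\|_\theta\ge c\,\theta^{\lfloor\bar d\rfloor}\|P\|_1$ for $\theta\le1$, with $c$ independent of $P$. Since $\lfloor\bar d\rfloor<\bar d$, there is a fixed $i$ for which $\bar d\log(1/\theta_i)>ih$. By \eqref{ratio}, every large record $k$ satisfies $a_{k+i}>a_k$. So the gaps between records are bounded. As $a_{k+1}\ge a_k-h$, condition \eqref{rec} holds for all $k$ with one constant.

\emph{Step 3: homogeneity.} By Steps 1 and 2, $r_{k+1}/r_k$ is bounded below. Put $H(r)^2=\int_{\mathbb B_1}|\Theta_*(r\zeta)|^2$. Then along any sequence $r\to0$, a subsequence of $\Theta_*(r\,\cdot)/H(r)$ converges to a nonzero polynomial. In particular the frequencies $N_i=\log\big(H(e^{-i})/H(e^{-i-1})\big)$ are bounded for large $i$.

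For a polynomial, $H(r)^2=\sum_ec_er^{2e}$ with $c_e\ge0$. Its frequencies therefore satisfy $N_1\le N_0$, with equality only if it is homogeneous of degree $N_0$. Passing to limits shows that for each non-integer $\alpha$ and all large $i$, $N_i\le\alpha$ implies $N_{i+1}\le\alpha$. Hence $N_i$ converges to some $d$, and every limit polynomial is homogeneous of degree $d$. Now \eqref{ratio} gives $r_{k+1}/r_k\to e^{-h/d}$, and $R_k\to\infty$ forces $d\ge q$.
\end{proof}

Let $Q_\tau$ be the degree $d$ part of the Taylor series of $\Theta(\cdot,\tau)$ at $0$. Let $\tau\in[\tau_k,\tau_{k+1}]$. By \eqref{theta} and \eqref{approx}, $e^{\tau_k}Q_\tau(r_k\,\cdot)\to P$ whenever $g_k\to P$. With Cauchy's estimate this gives
\begin{equation}\label{size}
|Q_\tau|\asymp e^{-\tau_k}r_k^{-d},\qquad r(\tau)\asymp r_k,\qquad|\partial_\tau Q_\tau|\le C|Q_\tau|/R_k .
\end{equation}

\begin{prop}\label{prof}
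The solution has profile $(Q_\tau,\kappa_\tau)$, and $d$ is even.
\end{prop}

\begin{proof}
Take any sequence of indices $k\to\infty$ and real points $x_k$ with $g_k\to P$, $\kappa_{\tau_k}\to\kappa$ and $x_k/r_k\to\zeta$. Put
$$U_k(y,s)=e^{-\tau_k\Lambda}u(x_k+e^{-\tau_k/q}y,\ T-e^{-\tau_k}s).$$
Fix $i$ with $|\zeta|<e^{ih/d}$. Apply \eqref{theta}, \eqref{approx} and Proposition \ref{radii}(iv) at the index $k-i$. Since $R_k\to\infty$, we obtain
\begin{equation}\label{conv}
U_k(y,s)\to(s+P(\zeta))^{-\Lambda}\kappa
\end{equation}
at $s=e^{ih}$, locally uniformly in $y$. By Lemma \ref{local}, \eqref{conv} then holds locally uniformly for $\max\{0,-P(\zeta)\}<s\le e^{ih}$.

If $P(\zeta)<0$, this contradicts $|s^\Lambda U_k|\le K$ as $s\downarrow-P(\zeta)$. Hence $P\ge0$ on $\R^n$, and $d$ is even.

If $P(\zeta)>0$, then $s^\Lambda(s+P(\zeta))^{-\Lambda}\kappa\to0$ as $s\to0$. So Lemma \ref{reg} applies from a fixed small $s_0$ for all large $k$. Thus $U_k$ is uniformly bounded near $y=0$ for $0<s\le s_0$, and it is equicontinuous there by interior estimates. In this case \eqref{conv} holds at $y=0$ uniformly down to $s=0$.

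In all cases the convergence at $y=0$ is uniform for those $s\in(0,1]$ for which $s+P(\zeta)$ is bounded below. Since $e^{\tau_k}Q_\tau(x_k)\to P(\zeta)$ for $\tau\in[\tau_k,\tau_{k+1}]$, no sequence can violate \eqref{profile}.
\end{proof}

\subsection{Proofs of Theorems \ref{main} and \ref{set}}

\begin{proof}[Proof of Theorem \ref{main}]
Suppose $r_k\to r_\infty>0$. Then $R_k$ grows exponentially. On $D(r_\infty)$ the functions $\xi_k$ are bounded, so \eqref{step} gives
$$|\xi_k|\le C\sum_{i\ge0}e^{-ih}/R_{k+i}\to0 .$$
Also $\eta_k\to0$, and $\Pi_k$ converges uniformly. By Proposition \ref{radii}(iii), $W(\cdot,\tau)$ converges uniformly on $D(r_\infty)$ to $\lim\Pi_k$. This is case 1.

If $r_k\to0$, Proposition \ref{prof} gives a profile of degree $d\ge q$. Section \ref{neutral} shows that $d=q$ gives case 2, and Section \ref{expo} shows that $d>q$ gives case 3.
\end{proof}

\begin{proof}[Proof of Theorem \ref{set}]
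Let $x_0$ be an ODE point which is not in the interior of $S$. Then $r_k\to0$ at $x_0$, and every small $r$ is comparable to some $r(\tau)$. By \eqref{profile}, for large $\tau$ the solution stays bounded on the open set where $|x-x_0|<Ar(\tau)$ and $Q_\tau(x-x_0)>e^{-\tau}/A$. Consequently:

\smallskip
$(*)$ As $r\to0$, every Hausdorff limit of $r^{-1}(S-x_0)\cap\overline{B_1}$ lies in the zero set of a nonzero homogeneous polynomial.
\smallskip

For $n=1$ this zero set is $\{0\}$, so $x_0$ is isolated in $S$.

Now let all points of $S$ be ODE points, and suppose $S\ne\Omega$. If $S$ had interior points, then, since $\Omega$ is connected, some ball contained in $S$ would touch the boundary of the interior of $S$ at a point $x_0\in\Omega$. This contradicts $(*)$. So $(*)$ holds at every point of $S$.

Suppose $\mathcal H^\alpha(S)>0$ for some $\alpha>n-1$. By the density theorem for Hausdorff content \cite[2.10.19]{Fe}, some $x_0\in S$ has $\limsup_{r\to0} r^{-\alpha}\mathcal H^\alpha_\infty(S\cap B_r(x_0))>0$. The content is upper semicontinuous under Hausdorff convergence of compact sets, and it vanishes on the zero set of a nonzero polynomial. This again contradicts $(*)$.
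\end{proof}

\subsection{Proof of Proposition \ref{shadow}}

Since $R_k$ grows exponentially, $\kappa_\tau$ converges to some $\kappa$. For large $\tau$ we may use the single chart $X=\Psi(W)$ of Lemma \ref{ode} at $\kappa$. In this chart
$$X_\tau=V(X)+e^{-\tau}\mathcal N[X],\qquad\mathcal N[X]=d\Psi(W)\,\A W .$$
Cauchy's estimates give
\begin{equation}\label{lip}
\|\mathcal N[X]\|_{r-\rho}\le C\rho^{-q},\qquad\|\mathcal N[X]-\mathcal N[\tilde X]\|_{r-\rho}\le C\rho^{-q}\|X-\tilde X\|_r .
\end{equation}
Put $I=8M$, $\rho(\tau)=e^{-3\tau/(4q)}$ and $\delta=e^{-\tau_j/4}$. Then $\rho_j=I\rho(\tau_j)$. Note that for large $k$
\begin{equation}\label{room}
r_k-r_k'=r_k^{1/2}e^{-\tau_k/(2q)}\gg\rho(\tau_k).
\end{equation}

\emph{Step 1: an ODE estimate.} Consider two curves in the chart which solve $X'=V(X)$ with forcing terms, starting at time $\tau_j$ with the same $(\vartheta,\nu)$. Let $Y$ be their difference, $Y_1$ its $\xi$-component, and $E$ the difference of the forcing terms. The $\vartheta$-component of $Y$ is at most $\int|E|$. Using \eqref{diss} for the $\nu$-component, we get
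\begin{equation}\label{o1}
|Y(\tau)|\le C\sup_{[\tau_j,\tau]}|Y_1|+C\int_{\tau_j}^\tau|E| .
\end{equation}
Also $|(e^{-\tau}Y_1)'|\le e^{-\tau}|E|$. Hence, on any interval $[\tau_j,\tau^*]$,
\begin{equation}\label{o2}
\sup e^{-\tau}|Y|\le C\inf e^{-\tau}|Y_1|+C\int_{\tau_j}^{\tau^*}e^{-\tau}|E|\,d\tau .
\end{equation}

\emph{Step 2: an approximate solution which stays near $\M$ forever.} For $0\le i\le I$ we define $X^i$ on $D(r_j-i\rho(\tau_j))\times[\tau_j,\infty)$, holomorphic in $z$, by
$$X^i_\tau=V(X^i)+E^i,\qquad E^0=0,\qquad E^i=e^{-\tau}\mathcal N[X^{i-1}].$$
At time $\tau_j$ its $(\vartheta,\nu)$-components are those of $X$. Its $\xi$-component is the bounded solution $-\int_\tau^\infty e^{\tau-\tau'}E_1^i\,d\tau'$.

By \eqref{diss}, $X^0$ stays well inside the chart. We have $e^{-\tau}\rho(\tau_j)^{-q}=\delta e^{-(\tau-\tau_j)}$. So \eqref{lip} and \eqref{o1} give, by induction, $|X^i-X^{i-1}|\le(C\delta)^i$. In particular all $X^i$ stay in the chart for large $j$. The function $\bar X=X^I$ has $\xi$-component $O(\delta)$. On $D(r_j-(I+1)\rho(\tau_j))$ it satisfies
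$$\bar X_\tau=V(\bar X)+e^{-\tau}\mathcal N[\bar X]+O(\delta^I),\qquad\delta^I=e^{-2M\tau_j}.$$
Put $Y=X-\bar X$ and define $f_j=e^{-\tau_j}Y_1(\cdot,\tau_j)$. Then (a) is clear for $l=j$.

Let $j<l\le Mj$. By \eqref{room} and Proposition \ref{radii}(iii), $Y$ is defined on all the domains used below. By \eqref{lip}, its forcing satisfies
\begin{equation}\label{force}
\|E(\tau)\|_{r-\rho}\le Ce^{-\tau}\rho^{-q}\|Y(\tau)\|_r+C\delta^I .
\end{equation}

\emph{Step 3: proof of (a).} For $0\le i\le I$ let
$$m_i=\sup_{\tau_j\le\tau\le\tau_l}e^{-\tau}\|Y(\tau)\|_{r_l-(I-i)\rho(\tau_j)} .$$
In \eqref{o2}, bound the infimum by the value at $\tau_l$, and use \eqref{force} with $\rho=\rho(\tau_j)$. This gives
$$m_i\le Ce^{-\tau_l}+C\delta m_{i+1}+C\delta^I\qquad(i<I).$$
Since $m_I\le1$ and $\delta^I\le e^{-\tau_l}$, we obtain $\|f_j\|_{r_l-\rho_j}\le m_0\le Ce^{-\tau_l}$.

\emph{Step 4: proof of (b).} This time let
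$$m_i=\sup_{\tau_j\le\tau\le\tau_l}e^{-\tau}\|Y(\tau)\|_{r_l+i\rho(\tau)} .$$
These domains shrink as $\tau$ increases. So a point which lies in the domain at time $\tau^*$ lies in it at all earlier times. In \eqref{o2}, bound the infimum by the value at $\tau_j$, and use \eqref{force} with $\rho=\rho(\tau)$. Since $\int_{\tau_j}^\infty e^{-\tau}\rho(\tau)^{-q}d\tau=4\delta$, we get
$$m_i\le C\|f_j\|_{r_l+\rho_j}+C\delta m_{i+1}+C\delta^I\qquad(i<I).$$
Hence $m_0\le C\|f_j\|_{r_l+\rho_j}+C\delta^I$. If $l$ is saturated, then $m_0\ge e^{-\tau_l}(\eps-C\delta)$. As $\delta^I=o(e^{-\tau_l})$, this proves (b). \qed

\section{The Neutral Case}\label{neutral}

Let $d=q$. By \eqref{size}, $|Q_\tau|\asymp R_k^{-q}\to0$. It remains to prove \eqref{law}.

Take any sequence $\tau\to\infty$, and choose $k$ with $\tau\in[\tau_k,\tau_{k+1}]$. Pass to a subsequence along which $e^\tau r_k^qQ_\tau\to P\ne0$ and $\kappa_\tau\to\kappa$. On a complex neighbourhood of $\zeta=0$,
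$$W(r_k\zeta,\tau)\to W_\infty=(1+P)^{-\Lambda}\kappa=\kappa-P\Lambda\kappa+\tfrac12P^2\Lambda(\Lambda+1)\kappa+O(P^3).$$
Differentiating the identities of Lemma \ref{ode} gives $d\xi(\kappa)=-\ell_\kappa$ and $d\xi(W_\infty)=-\ell_\kappa(1+P)^{\Lambda+1}$. By \eqref{theta},
$$e^{2\tau}r_k^q\,(\partial_\tau\Theta)(r_k\zeta,\tau)\to-\ell_\kappa(1+P)^{\Lambda+1}\A W_\infty .$$
Taking the terms of degree $q$, we find
$$e^{2\tau}r_k^{2q}\,\partial_\tau Q_\tau\to P\,\mathcal D_\kappa P-\tfrac12\mathcal D_\kappa(P^2).$$
The sequence was arbitrary, so \eqref{law} follows.

\begin{prop}\label{rates}
Suppose $\mathcal D_\kappa=b\Delta^m$ for a constant $b$. If $b<0$, case 2 does not occur. If $b>0$, then in case 2 we have $|Q_\tau|\asymp1/\tau$. Moreover
\begin{align*}
\tau Q_\tau&\to\frac{2\,q!}{b\,((2q)!-2(q!)^2)}\,x^q&&\text{if }n=1,\\
\tau Q_\tau-\frac{|E_\tau x|^2}{4b}&\to0&&\text{if }m=1,
\end{align*}
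where the $E_\tau$ are orthogonal projections of a fixed positive rank.
\end{prop}

\begin{proof}
Let $\mathbb E$ be the Gaussian mean with covariance $2\,\mathrm{Id}$. For $f$ homogeneous of degree $2j$ we have $\mathbb Ef=\Delta^jf/j!$. So \eqref{law} gives
$$\partial_\tau\mathbb EQ_\tau=-\frac{b\,m!}2\Big[\binom{2m}m\mathbb E(Q_\tau^2)-2(\mathbb EQ_\tau)^2\Big]+o(|Q_\tau|^2).$$
The bracket is at least twice the variance of $Q_\tau$, so it is comparable to $|Q_\tau|^2$. Also $\mathbb EQ_\tau\asymp|Q_\tau|$, because the limit points of $Q_\tau/|Q_\tau|$ are nonnegative. If $b<0$, then $\mathbb EQ_\tau$ is eventually positive and increasing, which contradicts $Q_\tau\to0$. If $b>0$, integration gives $|Q_\tau|\asymp1/\tau$.

For $n=1$ write $Q_\tau=ax^q$. Then $a'=-b\big(\frac{(2q)!}{2\,q!}-q!+o(1)\big)a^2$, and we integrate.

For $m=1$, \eqref{law} reads $\partial_\tau Q_\tau=-b|\nabla Q_\tau|^2+o(\tau^{-2})$. The ordered eigenvalues $\mu$ of the quadratic form $4b\tau Q_\tau$ are bounded and locally Lipschitz. They satisfy $d\mu/d\log\tau=\mu-\mu^2+o(1)$ almost everywhere. Hence each tends to $0$ or $1$, and at least one tends to $1$.
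\end{proof}

\section{The Exponential Case}\label{expo}

Let $d>q$. Then $R_{k+1}/R_k\to e^{h/q-h/d}>1$, so $\sum1/R_k<\infty$. By \eqref{size}, $Q_\tau$ converges to a nonzero polynomial $Q$, which is nonnegative by Proposition \ref{prof}. By \eqref{theta}, $\kappa_\tau$ converges to some $\kappa$. For $|x|\le Ar(\tau)$ we have $Q_\tau(x)-Q(x)=o(e^{-\tau})$. So \eqref{profile} holds with $(Q,\kappa)$. This is case 3, and the proof of Theorem \ref{main} is complete.

\section{Monotone Solutions}\label{appl}

In this section $u$ solves \eqref{FG}, and inequalities between vectors are componentwise. On the positive quadrant the system is cooperative and the components of $F$ are convex.

\begin{prop}\label{isode}
Suppose that near $0$ we have $u\ge0$, $\partial_tu\ge0$ and $|W|\le K$. If $0\in S$, then $0$ is an ODE point.
\end{prop}

\begin{proof}
Let $\mathcal K$ be the set of limits of $\lambda^\Lambda u(\sqrt\lambda\,x,T+\lambda t)$ as $\lambda\to0$. It is a compact, scale invariant set of solutions on $\R^n\times(-\infty,0)$. Each $U\in\mathcal K$ satisfies $U\ge0$, $U_t\ge0$ and $|(-t)^\Lambda U|\le K$. By Lemma \ref{reg}, $U$ does not vanish identically at any time. The strong maximum principle gives $U>0$. It also gives $U_t>0$, since otherwise $U$ would be stationary at all early times and hence zero.

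Fix $U\in\mathcal K$. With $t=-e^{-\tau}$, put $w(y,\tau)=(-t)^\Lambda U(\sqrt{-t}\,y,t)$ and
$$\varphi=\A w+F(w),\qquad\mathcal L=\A-\tfrac12y\cdot\nabla+G'(w)-1 .$$
Thus $\varphi$ is $(-t)^{\Lambda+1}U_t$ in the new variables, and
$$\varphi_\tau=\mathcal L\varphi,\qquad(\Delta w)_\tau=\mathcal L\Delta w+\sum_iF''(w)(\partial_iw,\partial_iw).$$
The functions $w$, $\varphi$ and $\Delta w$ are bounded. By compactness of $\mathcal K$, the components of $w$ and $\varphi$ have a positive lower bound on each ball, uniformly in $\tau$.

Let $\psi\ge0$ solve $-\psi_\tau=\mathcal L^*\psi$ for $\tau\le j$, where $\psi(\cdot,j)$ is a fixed bump function. It has Gaussian decay in $y$, which justifies the integrations by parts below. All constants will be independent of $j$. The moments $m_k=\int(1+|y|^2)^{k/2}(\psi_1+\psi_2)$ satisfy
$$|m_0'|\le C_1m_0,\qquad -m_k'\le(C_1+1-k/2)\,m_k+C(k)\,m_0,$$
with $C_1$ independent of $k$. For a fixed large $k$ this gives $m_k\le Cm_0$. So at least half of the mass of $\psi$ lies in a fixed ball. Since $\int\psi\cdot\varphi$ is constant, $m_0\asymp1$. The coupling coefficients are bounded below on balls. Local lower bounds for heat kernels therefore give $\psi_1,\psi_2\ge c_L>0$ on $B_L$ for $\tau\le j-1$.

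The function $J(\tau)=\int\psi\cdot\Delta w$ is bounded. For $\tau'<\tau''\le j-1$,
$$J(\tau'')-J(\tau')=\int_{\tau'}^{\tau''}\!\!\int\psi\cdot\sum_iF''(w)(\partial_iw,\partial_iw)\ge c_L'\int_{\tau'}^{\tau''}\!\!\int_{B_L}|\nabla w|^2 .$$
Letting $j\to\infty$ shows that $\int_\R\int_{B_L}|\nabla w|^2<\infty$ for every $L$. Hence $\Delta w\to0$ locally uniformly as $\tau\to\pm\infty$. By the moment bound, $J(\tau)\to0$ as $|\tau|\to\infty$, uniformly in $j\ge\tau+1$. The last inequality now gives $\nabla w\equiv0$.

So $U$ solves the ODE and tends to $0$ as $t\to-\infty$. The first integral $\frac{U_1^{p_2+1}}{p_2+1}-\frac{U_2^{p_1+1}}{p_1+1}$ therefore vanishes, and $U=(t_0-t)^{-\Lambda}\kappa$. The upper and lower bounds on $w$ force $t_0=0$. Hence $\mathcal K=\{(-t)^{-\Lambda}\kappa\}$, as required.
\end{proof}

\begin{proof}[Proof of Theorem \ref{mono}]
We first bound $W$, adapting the arguments of \cite{FM,De}. Fix $t_1\in(0,T)$. By Hopf's lemma, $Z=\partial_tu+\theta\Delta u$ is nonnegative at time $t_1$ for small $\theta>0$. It vanishes on $\partial\Omega$, and by convexity it is a supersolution of the linearized system. So $Z\ge0$ for $t\ge t_1$, which gives $\partial_tu\ge cF(u)$. By comparison and scaling, a nonzero nonnegative solution of $U'=cF(U)$ blows up within time $C/[U(0)]$, with $[\,\cdot\,]$ as in the proof of Lemma \ref{reg}. Hence $[u]\le C/(T-t)$, that is, $|W|\le K$. By Proposition \ref{isode}, all points of $S$ are ODE points.

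It remains to exclude case 1. If it occurs at one point, then $S=\Omega$ by Theorem \ref{set}, and so it occurs at every point. Let $x_*\in\partial\Omega$ be a point farthest from the origin, and let $e$ be the inner normal there. The caps $\{x\in\Omega:(x-x_*)\cdot e<\lambda\}$ shrink to $x_*$ as $\lambda\to0$. By Hopf's lemma, $\partial_eu(\cdot,t_1)>0$ near $x_*$. So for small $\lambda$ the reflected cap lies in $\Omega$, and at time $t_1$ the solution in the cap lies below its reflection. The comparison principle preserves this ordering. Hence $\partial_eu\ge0$ in a thin cap for all $t\ge t_1$.

Take a small ball $B_\rho(x_0)$ in this cap on which $W$ converges smoothly to $\kappa$. Since $\partial_tu=(T-t)^{-\Lambda-1}(F(W)+e^{-\tau}\A W)$, on this ball we have, for $t\ge t_1$,
$$\partial_tu_i\asymp(T-t)^{-\beta_i-1},\qquad|\nabla\partial_tu_i|\le C\partial_tu_i,\qquad|\partial_eu_i|\le C(T-t)^{-\beta_i}.$$
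By the second bound, $e^{-C't}(\rho^2-|x-x_0|^2)^2\,\partial_tu$ is a subsolution of the linearized system for large $C'$. Comparing it with the solution $\partial_eu$ gives $\partial_eu(x_0,t)\ge c\,\partial_tu(x_0,t)$. This contradicts the other two bounds as $t\to T$.
\end{proof}

\section{Appendix: Proof of Lemma \ref{three}}

We use Hadamard's theorem: the logarithm of the supremum of $|f|$ over concentric complex balls is a convex function of the logarithm of the radius. Normalize $\|f\|_c=1$.

If $b<c_0c$, apply it to the balls $\mathbb B_{c_0a}\subset D(a)$, $\mathbb B_b\supset D(b)$ and $\mathbb B_{c_0c}\subset D(c)$. This gives the first exponent. If $b\ge c_0c$, that exponent is nonpositive and there is nothing to prove.

For the second exponent, fix $z\in D(b)$ and put $z_t=(t/b)z$ for $0\le t\le b$. The ball with centre $z_t$ and radius $c_0(c-t)$ lies in $D(c)$. Let $\Phi(t)$ be the supremum of $|f|$ on the concentric ball of one quarter of this radius.

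Start at $t_0=\max\{0,2a-c\}$. The ball about $z_{t_0}$ of radius $c_0(a-t_0)$ lies in $D(a)$, and $(c-t_0)/(a-t_0)\le\max\{2,c/a\}$. So Hadamard's theorem gives
$$\Phi(t_0)\le\|f\|_a^{1/(1+t_2)}.$$
If $t\le t'\le t+c_0(c-t)/4$, the quarter ball at $t'$ lies in the half ball at $t$. Hence $\Phi(t')\le\Phi(t)^{1/2}$. Each full step multiplies $c-t$ by $1-c_0/4$. Moreover
$$\frac{c-t_0}{c-b}\le\frac{2(c-a)}{c-b}=2\,\frac{1-e^{-t_2}}{1-e^{-t_1}}\le\frac{2t_2}{t_1}.$$
So we reach $t=b$ after at most $C+C\log(t_2/t_1)$ steps. Since $|f(z)|\le\Phi(b)$, the second exponent follows. \qed

\end{document}
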